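# The Erdős–Pósa ratio of uncrossable cycle families in planar graphs is four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a nonempty uncrossable family of cycles in a planar graph or digraph. Let $\tau$ be the minimum number of vertices meeting all its cycles, and $\nu$ the maximum number of vertex-disjoint cycles in it. We prove that $\tau\le 4\nu-1$, and that the factor 4 is best possible, even for cycles through prescribed vertices in subcubic planar graphs. The optimal factor was previously known to lie between 2 and 8.38. The same upper bound holds for edges. In particular, every planar digraph has a feedback vertex set of size at most four times its maximum number of vertex-disjoint directed cycles. The proof has parallels with Garg and Kumar's method for making a primal-dual algorithm produce a discrete dual solution.

## 1. Introduction

Graphs are finite and loopless. They may be directed and may have parallel edges. The following definition is due to Goemans and Williamson [GW].

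**Definition.** A family $\mathcal C$ of cycles is *uncrossable* if the following holds. Let $C_1,C_2\in\mathcal C$, and let $P_2$ be a path in $C_2$ that shares only its endpoints with $C_1$. Then $C_1$ has a path $P_1$ between these endpoints such that $P_1+P_2\in\mathcal C$ and the edge set $(C_1-P_1)+(C_2-P_2)$ contains a cycle of $\mathcal C$.

The directed cycles of a digraph form an uncrossable family. In an undirected graph, so do all cycles, the odd cycles, the cycles through a prescribed vertex set, and the cycles containing exactly one of a set of demand edges [GW; STV, §2.1]. The last family encodes the disjoint paths problem.

The *Erdős–Pósa ratio* is the supremum of $\tau/\nu$. Its edge version compares edge transversals with edge-disjoint cycles. We determine both ratios for uncrossable families in planar graphs.

### Previous results

The known general upper bounds multiply the integrality gaps of the covering and packing linear programs. The covering gap is at most 3 [GW], and in fact at most 2.4 [BY]. Schlomberg, Thiele and Vygen [STV] bounded the packing gap and obtained the ratios 12 for vertices and 9.6 for edges. Schlomberg [S24] improved both to **8.38**.

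The best lower bounds recorded in [S24] are **2** for vertices and **4** for edges, the latter due to Král' (see [MYZ]). In December 2025, Puhlmann and Schlomberg [PS] still listed 8.38 as the best general upper bound. The subject is also treated in the dissertation [S26], whose full text I have not been able to consult.

| Family in a planar graph | Previous upper bound | This paper |
|---|---|---|
| Any uncrossable family, vertices | 8.38 [S24] | **4, tight** |
| Any uncrossable family, edges | 8.38 [S24] | **4, tight** |
| Cycles through prescribed vertices | 8.38 [S24] | **4, tight** |
| Directed cycles, vertices | 8.38 [S24], after [RS, CEM, STV] | **4** |
| Vertex-disjoint demand paths, supply plus demand planar | 8.38 [S24] | **4** |

Bounds of 4 or less were known for some individual families:

- all cycles: 3 for vertices [CFS, MYZ] and 4 for edges [MYZ];
- odd cycles: 4 for vertices [PS] and 2 for edges [KV];
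- edge-disjoint demand paths: 4, by Garg and Kumar [GK].

We do not improve these constants.

### New results

One statement covers both vertices and edges. Let $Z\subseteq V(G)$ meet every cycle of $\mathcal C$. A *$Z$-transversal* is a subset of $Z$ meeting every cycle of $\mathcal C$. A *$Z$-packing* is a set of cycles of $\mathcal C$, no two of which share a vertex of $Z$.

**Theorem 1.** Let $\mathcal C$ be a nonempty uncrossable family of cycles in a planar graph or digraph, and let $Z$ meet every cycle of $\mathcal C$. Then there are a $Z$-transversal $Y$ and a $Z$-packing $\mathcal P$ with
$$|Y|\le 4|\mathcal P|-1 .$$

Taking $Z=V(G)$ gives $\tau\le4\nu-1$. For the edge version, subdivide every edge and let $Z$ be the set of new vertices. Subdivision preserves uncrossability, because a subdivision vertex cannot be an endpoint of the path $P_2$ in the definition. This gives all the new upper bounds in the table.

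**Theorem 2.** For every $m\ge2$ there is a subcubic planar graph with a set of terminals such that the family of cycles through at least one terminal has $\tau\ge4m-1$ and $\nu\le m+1$.

Hence the Erdős–Pósa ratio is exactly 4. The proof of Theorem 1 also gives a vertex analogue of Garg and Kumar's half-integrality theorem, with thirds in place of halves.

**Theorem 3.** Under the hypotheses of Theorem 1, there are a $Z$-transversal $Y$ and a multiset $\mathcal Q$ of cycles of $\mathcal C$ such that every vertex of $Z$ lies on at most three members of $\mathcal Q$, and $|Y|\le|\mathcal Q|-1$.

### Method and credit

Garg and Kumar [GK] keep the dual solution discrete while the primal-dual algorithm runs, instead of rounding it afterwards. To do so they lower some costs, so that elements become tight before the dual has paid for them in full. They recover the loss by a sharper token count on a laminar tree.

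Our proof is loosely analogous, with an integral dual. In each round we pack some minimal cycles, and all their $Z$-vertices become tight. We also declare some further vertices tight, so that each group of touching minimal cycles behaves as a single object. A token count (Lemma 9) shows that each group costs only one or two more vertices. The main new tool is a lemma on planar hypergraphs (Lemma 7), which lets the packed cycles pay for all of this.

Several other ideas are borrowed:

- Minimal cycles and laminar witness families come from [GW, WGMV].
- Groups of touching odd faces, called clouds, are used in [KSS, PS].
- Packing minimal cycles and then recursing is the scheme of [STV].
- The Four Colour Theorem is used for related packing problems in [GKS, S24].
- The rooted induction in Lemma 7 is in the spirit of Thomassen's proof of 5-choosability [T].

Apart from elementary facts about plane graphs, the proof of Theorem 1 uses only the Four Colour Theorem [AH, RSST]: every loopless planar graph is 4-colourable.

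## 2. Uncrossing

Fix a polygonal embedding of $G$ in the plane. A cycle $C$ has an open interior $\operatorname{int}C$ and an open exterior $\operatorname{ext}C$, and it is the boundary of both.

A cycle $A$ is *inside* $C$ if $\operatorname{int}A\subseteq\operatorname{int}C$. It is *outside* $C$ if their interiors are disjoint. Two cycles *cross* if their interiors intersect and neither is inside the other.

We use the following fact repeatedly.

> **(∗)** Suppose $A$ is inside $C$. If $B$ is outside $C$, or $C$ is inside $B$, then $A\cap B\subseteq C$.

Indeed, $A$ lies in $C\cup\operatorname{int}C$, and in both cases $B$ avoids $\operatorname{int}C$.

The cycles of an uncrossable family that avoid a given vertex set again form an uncrossable family. The next two lemmas are standard [GW]. We include proofs for completeness.

**Lemma 4.** Let $\mathcal C$ be uncrossable and let $C_1,C_2\in\mathcal C$ cross. Then there are $C',C''\in\mathcal C$ contained in $C_1\cup C_2$ such that $\operatorname{int}C'\subsetneq\operatorname{int}C_1$ and $V(C')\cap V(C'')\subseteq V(C_1)\cap V(C_2)$.

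*Proof.* If $C_2$ avoided $\operatorname{int}C_1$, then $C_1$ would be inside or outside $C_2$. If $C_2$ avoided $\operatorname{ext}C_1$, then $C_2$ would be inside $C_1$. So $C_2$ meets both regions. It therefore has a subpath $P_2$ with distinct endpoints on $C_1$ and all other points in $\operatorname{int}C_1$.

Take $P_1$ from the definition of uncrossability. Put $C'=P_1+P_2$, and let $C''\in\mathcal C$ be contained in $(C_1-P_1)+(C_2-P_2)$. The path $P_2$ divides $\operatorname{int}C_1$ into two regions, one of which is $\operatorname{int}C'$.

A vertex of $C'$ that lies on only one of $C_1,C_2$ is an inner vertex of $P_1$ or $P_2$. It is incident with no edge of $(C_1-P_1)+(C_2-P_2)$, so it is not on $C''$. ∎

**Lemma 5.** Let $S$ be an inclusion-minimal vertex set meeting all cycles of an uncrossable family. Then the family contains pairwise non-crossing cycles $W_v$ $(v\in S)$ with $V(W_v)\cap S=\{v\}$.

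*Proof.* Call a cycle of the family a *witness* for $v$ if it meets $S$ exactly in $v$. By minimality, each $v\in S$ has a witness. Choose the witnesses so that the list of their enclosed areas, sorted increasingly, is lexicographically smallest.

Suppose $W_u$ and $W_v$ cross, where the area of $W_u$ is at most that of $W_v$. Apply Lemma 4 with $C_1=W_u$ and $C_2=W_v$. Each of $C',C''$ meets $S$, and can do so only in $u$ or $v$. Neither $u$ nor $v$ lies on both. So one of them is a witness for $u$ and the other for $v$. Since $C'$ has smaller area than $W_u$, using these witnesses makes the list lexicographically smaller, a contradiction. ∎

## 3. A lemma on planar hypergraphs

A *hypergraph* $H=(N,\mathcal E)$ has a set $N$ of *nodes* and a multiset $\mathcal E$ of subsets of $N$, called *hyperedges*. It is *planar* if its bipartite node–hyperedge incidence graph is planar. For $\mathcal A\subseteq\mathcal E$, let $c(\mathcal A)$ be the number of connected components of $(N,\mathcal A)$, counting isolated nodes.

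We first find a reducible configuration at any prescribed node.

**Lemma 6.** Let $H$ be a planar hypergraph in which every hyperedge has at least four nodes and no hyperedge is contained in another. Let $r$ be a node that lies in some hyperedge. Then there are

- a set $\mathcal B$ of one or two hyperedges containing $r$, with union $X$,
- a set $P\subseteq X\setminus\{r\}$ with $|P|=|\mathcal B|$, and
- a node $s\in X\setminus(P\cup\{r\})$,

such that every hyperedge $g$ satisfies at least one of
$$\text{(i)}\quad |g\cap(P\cup\{r\})|\le1,\qquad\qquad \text{(ii)}\quad |g\cap(P\cup\{r,s\})|+|g\setminus X|\le3 ,$$
and the members of $\mathcal B$ satisfy (ii).

*Proof.* Embed the incidence graph in the plane. Let $e_1,\dots,e_d$ be the hyperedges containing $r$, in their cyclic order around $r$. For a node $q\ne r$, put $I(q)=\{i:q\in e_i\}$. Indices are ordinary integers, not residues.

**Case A: some node $p$ has $|I(p)|=1$.** Let $f$ be the unique hyperedge containing $r$ and $p$. Take $\mathcal B=\{f\}$, $P=\{p\}$ and any $s\in f\setminus\{r,p\}$. Then $f$ satisfies (ii), and every other hyperedge satisfies (i).

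From now on, every nonempty $I(q)$ has at least two elements. Planarity gives:

> **(1)** There are no distinct nodes $p,q\neq r$ and indices $i<j<k<l$ with $i,k\in I(p)$ and $j,l\in I(q)$.

Otherwise the cycle $r\,e_i\,p\,e_k$ would separate $e_j$ from $e_l$, although the path $e_j\,q\,e_l$ avoids it.

*Claim. There is an index $j$ such that for every $q\in e_j\setminus\{r\}$, the set $I(q)$ equals $\{j-1,j\}$, equals $\{j,j+1\}$, or contains $\{j-1,j,j+1\}$.*

Call $(i,k)$ a *chord* if $k\ge i+2$ and $i,k\in I(p)$ for some $p$. If there is no chord, any $j$ works. Otherwise choose a chord $(i,k)$ with $k-i$ minimum, let $p$ be a node defining it, and put $j=i+1$. Let $q\in e_j\setminus\{r\}$.

If $q=p$, then $k=j+1$, since otherwise $(j,k)$ would be a shorter chord. So $I(q)\supseteq\{j-1,j,j+1\}$.

If $q\ne p$, then (1) gives $I(q)\subseteq\{i,\dots,k\}$. An index $l\ge j+2$ in $I(q)$ would give a shorter chord $(j,l)$. So $I(q)\subseteq\{j-1,j,j+1\}$. As $j\in I(q)$ and $|I(q)|\ge2$, the claim follows.

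Fix such a $j$, and put
$$e=e_j,\qquad L=\{q:I(q)=\{j-1,j\}\},\qquad R=\{q:I(q)=\{j,j+1\}\}.$$
At most one node other than $r$ lies in all of $e_{j-1},e_j,e_{j+1}$, since the incidence graph contains no $K_{3,3}$. As $|e|\ge4$, we get $|L|+|R|\ge2$.

Reversing the numbering if necessary, assume $|L|\ge|R|$. Then $L\neq\emptyset$, so $f=e_{j-1}$ exists, and $e\setminus f=R$. Choose $s\in f\setminus e$, which is possible because $f\not\subseteq e$.

**Case B: $|R|\le1$.** Take $\mathcal B=\{f\}$ and $P=\{p\}$ for any $p\in L$. The left side of (ii) is $3$ for $f$, and $2+|R|\le3$ for $e$. No other hyperedge contains both $r$ and $p$, so all others satisfy (i).

**Case C: $|R|\ge2$.** Put $f'=e_{j+1}$. Choose $p'\in R$ and distinct $p_1,p_2\in L$.

Suppose that for both $a=1,2$ some hyperedge $g_a\ne e$ contains $p_a$ and $p'$. Then $r\notin g_a$, because $I(p_a)\cap I(p')=\{j\}$. The set $\{f',p',g_1,g_2\}$ is connected in the incidence graph and is adjacent to each of $r,p_1,p_2$. Both $e$ and $f$ are also adjacent to these three nodes. This gives a $K_{3,3}$ minor, a contradiction.

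So for some $p\in\{p_1,p_2\}$, the only hyperedge containing $p$ and $p'$ is $e$. Take $\mathcal B=\{f,f'\}$ and $P=\{p,p'\}$.

The hyperedges $e,f,f'$ are contained in $X=f\cup f'$, and they miss $s,p',p$ respectively. So they satisfy (ii). Every other hyperedge contains at most one of $r,p,p'$, and satisfies (i). ∎

**Lemma 7.** Let $H=(N,\mathcal E)$ be a planar hypergraph with a hyperedge of size at least three, and let $r\in N$. Then there are $Q\subseteq N$ and $\mathcal A\subseteq\mathcal E$ such that
$$r\in Q,\qquad |Q\cap g|\le3\ \text{ for all }g\in\mathcal E,\qquad |Q|\ge|\mathcal A|+c(\mathcal A)+1 .$$

*Proof.* Use induction on $|N|+|\mathcal E|$.

If all hyperedges have size at most three, take $Q=N$ and let $\mathcal A$ consist of one hyperedge of size three. Then $c(\mathcal A)=|N|-2$, as required. So assume that some hyperedge has size at least four.

If a hyperedge $g$ has size at most three, or is contained in another hyperedge, delete it and apply induction. A hyperedge of size at least four remains, and $|Q\cap g|\le3$ holds automatically.

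If $r$ lies in no hyperedge, delete $r$ and apply induction with any root. Then restore $r$ and add it to $Q$. Both $|Q|$ and $c(\mathcal A)$ increase by one.

In the remaining case, Lemma 6 gives $\mathcal B,X,P,s$. Form a hypergraph $H'$ on $(N\setminus X)\cup\{r\}$ by deleting $\mathcal B$ and identifying all nodes of $X$ with $r$. Thus $g\notin\mathcal B$ becomes $g'=(g\setminus X)\cup\{r\}$ if it meets $X$, and $g'=g$ otherwise. The incidence graph of $H'$ arises by contracting the connected set $X\cup\mathcal B$, so $H'$ is planar.

*Suppose $H'$ has a hyperedge of size at least three.* Induction with root $r$ gives $Q'$ and $\mathcal A'$. Put $Q=Q'\cup P$. Let $\mathcal A$ consist of $\mathcal B$ and the hyperedges corresponding to $\mathcal A'$. The number of components is unchanged and $|P|=|\mathcal B|$, so the required inequality holds.

We have $Q\cap X=P\cup\{r\}$. Hence $|Q\cap g|\le3$ if $g$ satisfies (ii). The same holds if $g$ avoids $X$, since then $g'=g$. Any other $g$ satisfies (i) and has $r\in Q'\cap g'$. It contains at most two nodes of $Q$ outside $X$ and at most one in $X$.

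*Suppose all hyperedges of $H'$ have size at most two.* Put $Q=(N\setminus X)\cup P\cup\{r,s\}$ and $\mathcal A=\mathcal B$. Then $c(\mathcal A)=|N\setminus X|+1$, so $|Q|=|\mathcal A|+c(\mathcal A)+1$.

Again $|Q\cap g|\le3$ if $g$ satisfies (ii) or avoids $X$. Any other $g$ has at most one node outside $X$, because $|g'|\le2$. By (i), it has at most two nodes in $P\cup\{r,s\}$. ∎

We also use the following consequence of the Four Colour Theorem.

> **(4C)** If all hyperedges of a planar hypergraph have size at most three, its nodes can be 4-coloured so that nodes in a common hyperedge get different colours.

To see this, replace each hyperedge of size three in the embedded incidence graph by a triangle on its nodes, and each hyperedge of size two by an edge. Delete the smaller hyperedges. The resulting graph is planar.

## 4. Clouds

Let $G,\mathcal C,Z$ be as in Theorem 1. Call $F\in\mathcal C$ *minimal* if no cycle of $\mathcal C$ has interior properly contained in $\operatorname{int}F$. Every cycle of $\mathcal C$ has a minimal cycle inside it.

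By Lemma 4, a minimal cycle crosses no cycle of $\mathcal C$. It is therefore inside or outside each of them. In particular, distinct minimal cycles have disjoint interiors.

Join two minimal cycles if they share a vertex of $Z$. The connected components of this graph are the *clouds*. Cycles in different clouds share no vertex of $Z$. For a cloud $K$ we define:

- A *connector* of $K$ is a set $T\subseteq Z$ such that $K$ stays connected when cycles are joined only if they share a vertex of $T$.
- $O_K$ is the unbounded face of the plane graph $\bigcup_{F\in K}F$.
- A vertex of that graph is *exposed* if it lies on the boundary of $O_K$.

**Lemma 8.** Every cloud $K$ has a connector $T$ and a nonempty $Z$-packing $\mathcal P\subseteq K$ such that one of the following holds:

- **(a)** $|T|+2\le4|\mathcal P|$;
- **(b)** $|T|+1\le4|\mathcal P|$, and no $Z$-vertex on a cycle of $\mathcal P$ is exposed.

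Moreover, there is a multiset $\mathcal Q$ of cycles of $K$ with $|T|+2\le|\mathcal Q|$ that uses each vertex of $Z$ at most three times.

*Proof.* Let $H$ be the hypergraph with node set $K$ and one hyperedge $e_v=\{F\in K:v\in V(F)\}$ for each $v\in Z$ lying on a cycle of $K$. It is connected. It is also planar: place each node $F$ in $\operatorname{int}F$ and join it within $\operatorname{int}F$ to the $Z$-vertices of $F$.

*Case 1: some hyperedge has size at least three.* Take $Q$ and $\mathcal A$ from Lemma 7. Since $H$ is connected, adding at most $c(\mathcal A)-1$ hyperedges to $\mathcal A$ connects all nodes. The corresponding vertices form a connector $T$ with
$$|T|\le|\mathcal A|+c(\mathcal A)-1\le|Q|-2 .$$
Apply (4C) to the restriction of $H$ to $Q$, and let $\mathcal P$ be a largest colour class. It is a $Z$-packing with $4|\mathcal P|\ge|Q|\ge|T|+2$, so (a) holds. For the last assertion take $\mathcal Q=Q$.

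*Case 2: all hyperedges have size at most two.* Let $n=|K|$. A spanning tree gives a connector $T$ with $|T|=n-1$.

Add a new node $o$, and put it in $e_v$ for every exposed $v\in Z$. Drawing $o$ in $O_K$ shows that the hypergraph remains planar. Its hyperedges have size at most three, so we may colour it by (4C). This divides $K$ into four $Z$-packings $\mathcal P_0,\dots,\mathcal P_3$, where $\mathcal P_0$ has the colour of $o$.

If some $i$ has $4|\mathcal P_i|\ge n+1$, then $\mathcal P_i$ satisfies (a). Otherwise all four classes have size exactly $n/4$. Then $\mathcal P_0$ satisfies (b), because none of its cycles shares a hyperedge with $o$.

For $\mathcal Q$, take every cycle of $K$ once and one of them a second time. ∎

## 5. The token count

**Lemma 9.** Let $K_1,\dots,K_t$ be all the clouds of $\mathcal C$, with connectors $T_1,\dots,T_t$. For each $i$, let $U_i$ be a set of $Z$-vertices lying on cycles of $K_i$. Put $\varepsilon_i=1$ if $U_i$ contains an exposed vertex of $K_i$, and $\varepsilon_i=0$ otherwise.

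Suppose $Y'\subseteq Z$ meets every cycle of $\mathcal C$ that avoids $U=\bigcup_iU_i$. Then $\mathcal C$ has a $Z$-transversal $Y$ with
$$|Y|\le|Y'|+\sum_{i=1}^t\bigl(|T_i|+1+\varepsilon_i\bigr)-1 .$$

*Proof.* Let $T=\bigcup_iT_i$, and let $\mathcal C^*$ be the family of cycles of $\mathcal C$ that avoid $Y'\cup T$. The set $U$ meets all of them. Choose an inclusion-minimal $S\subseteq U$ that meets all of them. Then $Y=Y'\cup T\cup S$ is a $Z$-transversal, and it remains to prove
$$|S|\le t-1+\sum_i\varepsilon_i. \tag{2}$$

Apply Lemma 5 to $\mathcal C^*$ to obtain non-crossing witnesses $W_v$ $(v\in S)$. Arrange them in a rooted tree by containment of interiors, with an extra root representing the whole plane. We regard every cycle as inside the root. The tree has $|S|+1$ nodes and $|S|$ edges.

**Each cloud is entirely inside or entirely outside each witness.** Otherwise, by the definition of a connector, there would be two cycles of some $K_i$, one inside $W_v$ and one outside, sharing a vertex of $T_i$. By (∗) that vertex would lie on $W_v$. But $W_v$ avoids $T$.

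Define the *home* of a cloud to be the lowest tree node that it is inside. Every leaf of the tree is a home, since every witness has a minimal cycle of $\mathcal C$ inside it. If $S=\emptyset$, the root is a home because $t\ge1$.

Let $h\le t$ be the number of homes. Each of the other $|S|+1-h$ tree nodes has at least one child. Therefore
$$\text{the total number of children of homes is at most } |S|-(|S|+1-h)\le t-1. \tag{3}$$

Now let $v\in S$. Choose $i$ with $v\in U_i$, and a cycle $F\in K_i$ through $v$. There are two types of such vertices.

**Type 1: $K_i$ is inside $W_v$.** Suppose the home of $K_i$ were $W_u$ with $u\ne v$. Then $F$ would be inside $W_u$, and $W_u$ inside $W_v$. By (∗), $v$ would lie on $W_u$, which is impossible. So $W_v$ is the home of $K_i$, and each cloud accounts for at most one vertex of this type.

Moreover, $\operatorname{ext}W_v$ is connected, unbounded and disjoint from all cycles of $K_i$. It is therefore contained in $O_{K_i}$. Since $v$ lies in its closure, $v$ is exposed and $\varepsilon_i=1$. Hence there are at most $\sum_i\varepsilon_i$ vertices of Type 1.

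**Type 2: $K_i$ is outside $W_v$.** We show that the parent $a$ of $W_v$ is the home of $K_i$.

First, $K_i$ is inside $a$. This is clear if $a$ is the root. If $a=W_u$ and $K_i$ were outside it, then (∗) would give $v\in W_v\cap F\subseteq W_u$, which is impossible.

Second, $K_i$ is inside no child $W_x$ of $a$. Such a child would have $x\ne v$, so $W_v$ would be outside $W_x$. Then (∗) would give $v\in F\cap W_v\subseteq W_x$, which is again impossible.

So $W_v$ is a child of a home. By (3), there are at most $t-1$ vertices of Type 2. This proves (2). ∎

## 6. Proofs of Theorems 1 and 3

*Proof of Theorem 1.* Use induction on $|\mathcal C|$. For each cloud $K_i$, take $T_i$ and $\mathcal P_i$ from Lemma 8. Let $U_i$ be the set of $Z$-vertices on cycles of $\mathcal P_i$, and define $\varepsilon_i$ as in Lemma 9. In both cases (a) and (b),
$$|T_i|+1+\varepsilon_i\le4|\mathcal P_i| .$$

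Let $\mathcal C'$ be the family of cycles of $\mathcal C$ that avoid $U=\bigcup_iU_i$. It is uncrossable. It is smaller than $\mathcal C$, because it contains no cycle of $\mathcal P_1$. So it has a $Z$-transversal $Y'$ and a $Z$-packing $\mathcal P'$ with $|Y'|\le4|\mathcal P'|$: use induction if $\mathcal C'\ne\emptyset$, and take both sets empty otherwise.

The union $\mathcal P=\mathcal P'\cup\mathcal P_1\cup\dots\cup\mathcal P_t$ is disjoint and is a $Z$-packing, since different clouds share no vertex of $Z$ and the cycles of $\mathcal P'$ avoid $U$. Lemma 9 gives a $Z$-transversal $Y$ with
$$|Y|\le4|\mathcal P'|+4\sum_i|\mathcal P_i|-1=4|\mathcal P|-1. \qquad ∎$$

*Proof of Theorem 3.* Run the same induction with the multisets $\mathcal Q_i$ of Lemma 8 in place of the $\mathcal P_i$. Now $|T_i|+1+\varepsilon_i\le|\mathcal Q_i|$. A vertex of $U$ is used at most three times within its cloud, and never by another cloud or by the recursion. Lemma 9 gives $|Y|\le|\mathcal Q|-1$. ∎

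**Algorithm.** Both proofs give polynomial-time algorithms if $\mathcal C$ has a *support oracle*. This is an oracle that returns the union of the cycles of $\mathcal C$ avoiding a given edge set. All the examples in Section 1 have a polynomial-time support oracle, and such an oracle yields the minimal cycles in polynomial time [STV, §2.2 and §3.1].

There are at most $|Z|$ rounds. The proofs of Lemmas 6 and 7 are constructive, with one recursive call per step. Planar graphs can be 4-coloured in polynomial time [RSST]. The set $S$ in Lemma 9 is found by discarding redundant vertices of $U$ one at a time. The witnesses are needed only in the analysis.

## 7. The lower bound

We first construct a triangulation with few disjoint cuts. Its dual gives a proof of the lower bound 4 for edges, which is originally due to Král' (see [MYZ]). We then transfer the bound to vertices.

For $1\le i\le m$, let $V_i=\{(i,x):x\in\mathbb Z_8,\ x\equiv i \bmod 2\}$. Join $(i,x)$ to $(i,x+2)$ and, if $i<m$, to $(i+1,x\pm1)$. This is a stack of square antiprisms. It is planar, and all its faces are triangles except for the two 4-cycles on $V_1$ and $V_m$. Add a diagonal to each of these two faces. The result is a triangulation $\Delta$ with $4m$ vertices.

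For a vertex set $X$, write $\delta(X)$ for the set of edges with exactly one end in $X$.

**Lemma 10.** $\Delta$ has at most $m+1$ pairwise disjoint nonempty edge cuts.

*Proof.* Let $\delta(X_1),\dots,\delta(X_k)$ be such cuts. Say that $X_j$ *splits* a subgraph if it contains some but not all of its vertices. A split triangle has two of its three edges in the cut, so each triangle is split by at most one $X_j$.

For $1\le i<m$, let $A_i$ be the antiprism on $V_i\cup V_{i+1}$. The second coordinate identifies its vertices with $\mathbb Z_8$, and it contains the eight triangles $\{x,x+1,x+2\}$. A set that splits $A_i$ separates at least two of the pairs $\{x,x+1\}$, so it splits at least three of these triangles. Hence at most two of the sets $X_j$ split $A_i$.

Let $A_0$ and $A_m$ be the 4-cycles on $V_1$ and $V_m$. Each is also split by at most two of the sets, since each such cut uses at least two of its four edges.

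Let each of $A_0,\dots,A_m$ divide one token equally among the sets $X_j$ that split it. We show that every $X_j$ receives at least one token.

If $X_j$ splits a layer $V_i$, it receives at least $1/2$ from each of $A_{i-1}$ and $A_i$. Otherwise $X_j$ is a union of layers, and it contains exactly one of $V_i,V_{i+1}$ for some $i$. It then splits all eight triangles of $A_i$. No other set can split $A_i$, so $X_j$ receives that whole token.

Therefore $k\le m+1$. ∎

*Proof of Theorem 2.* Let $G_0$ be the planar dual of $\Delta$. It is cubic, with $8m-4$ vertices and $12m-6$ edges.

Build $G$ as follows. Replace each vertex $u$ of $G_0$ by a triangle with vertices $x_{u,e}$, one for each edge $e$ at $u$. Replace each edge $e=uv$ by a path $B_e=x_{u,e}\,t_e\,x_{v,e}$. The graph $G$ is planar and subcubic, and the paths $B_e$ partition its vertices. The terminals are the vertices $t_e$.

*Packing.* For a cycle $C$ of $G$ through a terminal, let $E_C=\{e:t_e\in V(C)\}$. This set is nonempty. The cycle uses an even number of the three edges leaving each triangle, so every vertex of $G_0$ has even degree in $E_C$. By planar duality, $E_C$ corresponds to a nonempty cut of $\Delta$. Vertex-disjoint cycles give disjoint cuts, so $\nu\le m+1$ by Lemma 10.

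*Transversal.* Let $Y\subseteq V(G)$ with $|Y|\le4m-2$. At least $(12m-6)-(4m-2)=8m-4$ of the paths $B_e$ avoid $Y$. Since $G_0$ has $8m-4$ vertices, the corresponding edges contain a cycle of $G_0$. Joining consecutive paths $B_e$ along this cycle by triangle edges gives a cycle of $G$ that passes through terminals and avoids $Y$. Hence $\tau\ge4m-1$. ∎

## 8. What remains open

Theorems 1 and 2 determine the ratio for uncrossable families as a class, and for cycles through prescribed vertices. The exact vertex ratios for directed cycles, odd cycles and all cycles remain open. The last of these is the subject of Jones' conjecture. Our proof allows vertex capacities 1 and $\infty$. It does not decide whether the factor 4 holds for arbitrary integer vertex capacities.
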